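# Communication with Two or More Disturbance Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rate–disturbance region of Bandemer and El Gamal is studied beyond the single constraint case. For deterministic channels with two constraints, their inner bound is shown to achieve at least 3/4 of the capacity at every pair of disturbance rates. The constant 3/4 is optimal, even if the bound is applied to blocks of any fixed length. No other computable bound closes the gap: there is an absolute constant $\theta<1$ such that no algorithm approximates the capacity of these channels within the factor $\theta$. For noisy channels with $K$ constraints, superposition coding is shown to achieve a fraction $2/(K+1)$ of the capacity, and to be optimal when the side receivers form a degraded chain.

## I. Introduction

Alice sends a message to Bob, and $K$ other listeners cannot help overhearing her. Listener $j$ tolerates unwanted information at a rate $(1/n)I(X^n;Z_j^n)$ of at most $D_j$. How fast can Alice talk? Bandemer and El Gamal [1] asked this question in order to isolate the sender's side of the interference channel, and they answered it for $K=1$. For deterministic channels with $K=2$, they found an inner bound that is tight in several special cases, and left the general case open. To our knowledge, later work has treated several such constraints only for the scalar Gaussian channel [2].

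We show that the inner bound of [1] is not tight, determine its worst-case loss exactly, and prove that the true region cannot be computed, even within a fixed constant factor. We also extend the single constraint theorem of [1] to any $K$, exactly for degraded side receivers and approximately in general.

The case $K=2$ is an instance of the entropy characterization problem for three channels [3]. The inner bound has the same form as the Zhang–Berger region for multiple descriptions [4]; see also [5]. That region was recently shown not to be tight, by a two-letter construction with a small numerical gap [6], as was Marton's region [7]. The closest uncomputability result known to us is due to Xiao [8], who rules out additive approximation of quantum capacity; see [9] for Gaussian networks and further references. We borrow from [8] the idea of reading a finite permutation action off the coordinates of a good code, with random identifiers certifying that paths close. Like [8], we rely on the undecidability theorem of Bowen, Chapman, and Vidick [10]. We recover the permutations by a different argument, and our relative gap does not depend on the instance. Our channels use random bipartite graphs in which one edge serves several coordinates, an idea of Feige and Verbitsky [11].

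The next section states the results. The proofs follow, with three lemmas deferred to the Appendix.

## II. Definitions and main results

Consider a memoryless channel $p(y,z_1,\dots,z_K|x)$ with finite alphabets. As in [1], a tuple $(R,D_1,\dots,D_K)$ is *achievable* if there is a sequence of $(2^{nR},n)$ codes with uniform messages, vanishing probability of error at receiver $Y$, and $\limsup_n (1/n)I(X^n;Z_j^n)\le D_j$ for all $j$. The *rate–disturbance region* $\mathscr R$ is the closure of the set of achievable tuples. It is convex by time sharing. The *capacity* at $D=(D_1,\dots,D_K)$ is $C(D)=\max\{R:(R,D)\in\mathscr R\}$. Logarithms have base 2.

### A. Rate–disturbance region for $K$ disturbance constraints

Let $\mathscr S$ be the closed convex hull of the nonnegative tuples such that

$$R\le I(X;Y),\qquad D_{\pi(k)}\ge I(U^k;Y)+I(X;Z_{\pi(k)}|U^k),\quad k\in[1:K],$$

for some permutation $\pi$ and some pmf $p(u_1,\dots,u_K,x)$.

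**Theorem 1.** For every channel with $K$ disturbance constraints:

(a) $\mathscr S\subseteq\mathscr R$.

(b) If $(R,D)\in\mathscr R$, then $(2R/(K+1),D)\in\mathscr S$.

(c) If $Z_j$ is a stochastically degraded version of $Z_{j+1}$ for all $j<K$, then $\mathscr R=\mathscr S$, and the identity permutation suffices.

*Remark 1.* For $K=1$ this is Theorem 1 of [1]. Part (c) extends Corollary 3 of [1] to noisy channels and all $K$, and assumes nothing about $Y$. We do not claim that the factor in (b) is optimal for $K\ge2$.

### B. The deterministic channel with two disturbance constraints

Now let $Y,Z_1,Z_2$ be functions of $X$. The inner bound of [1, Theorem 3] is the closed convex hull $\mathscr I$ of the nonnegative triples such that, for some $p(u,x)$,

$$\begin{aligned}
R&\le H(Y),\\
D_1+D_2&\ge I(Z_1;Z_2|U),\\
R-D_j&\le H(Y|Z_j,U),\qquad j=1,2,\\
R-D_1-D_2&\le H(Y|Z_1,Z_2,U)-I(Z_1;Z_2|U),\\
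2R-D_1-D_2&\le H(Y|Z_1,Z_2,U)+H(Y|U)-I(Z_1;Z_2|U).
\end{aligned}\tag{1}$$

Let $C_k(D)$ be the largest rate per channel use obtained by applying this bound to blocks of $k$ channel uses.

**Theorem 2 (Worst-case loss).**

(a) For every deterministic channel and every $D$,

$$C(D)-C_1(D)\le\min\Big\{\frac{C(D)}4,\ \frac{D_1D_2}{D_1+D_2}\Big\},$$

where $0/0=0$.

(b) For every $k\ge1$ and $\varepsilon>0$, there are a deterministic channel and a pair $D$ with $C_k(D)<(3/4+\varepsilon)\,C(D)$.

**Theorem 3 (Inapproximability).** There is an absolute constant $\theta<1$ with the following property. No algorithm, given a deterministic channel with two disturbance constraints and positive integers $D_1,D_2$, always outputs a number in $[\theta C(D),\,C(D)]$.

*Remark 2.* Consequently $\mathscr R$ has no characterization by finitely many non-strict entropy inequalities over auxiliary variables with computably bounded alphabets. By compactness, such a characterization would certify that a point lies outside $\mathscr R$, and hence would certify that the machines in our reduction do not halt. The same holds for all $K\ge2$, by adding constant side receivers.

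*Remark 3.* The region $\mathscr I$ is computable, since the convex cover method [12] bounds the alphabet of $U$. The best factor that an algorithm can guarantee therefore lies in $[3/4,\theta]$. We have not determined it, and our $\theta$ is close to 1. We expect the answer to be $3/4$.

## III. Proofs for $K$ disturbance constraints

### A. Achievability proof of Theorem 1

*Codebook generation.* Take $\pi$ to be the identity. Generate a superposition codebook with layers $U_1,\dots,U_K,X$, at rates slightly below $I(U_k;Y|U^{k-1})$ and $I(X;Y|U^K)$. Successive decoding succeeds by the packing lemma [12]. Remove the vanishing fraction of messages whose codewords are not jointly $\varepsilon$-typical.

*Analysis of disturbance rate.* Let $M^k$ be the indices of the first $k$ layers. By memorylessness, concavity of mutual information, and typicality,

$$I(X^n;Z_k^n)\le H(M^k)+\sum_i I(X_i;Z_{ki}|U_{1i},\dots,U_{ki})\le n\big(I(U^k;Y)+I(X;Z_k|U^k)+\delta(\varepsilon)\big),$$

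where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$. This proves (a).

Applying (a) to blocks, with constant auxiliaries, shows that for every $p(x^n)$,

$$\tfrac1n\big(I(X^n;Y^n),I(X^n;Z_1^n),\dots,I(X^n;Z_K^n)\big)\in\mathscr R.\tag{2}$$

Conversely, by Fano's inequality, every point of $\mathscr R$ is dominated, up to an arbitrarily small error, by points of the form (2) with $n$ arbitrarily large. Since $\mathscr S$ and $\mathscr I$ are closed, it suffices to compare them with such points.

### B. Converse of Theorem 1

Let $(R,D)$ be the point (2). Let $T\sim\mathrm{Unif}[1:n]$, and put $Q=(T,Y^{T-1})$, $U_k=Z_{k,T+1}^n$, and $X=X_T$. Then $I(X;Y|Q)=R$. For $G=(Z_1,\dots,Z_k)$, memorylessness and Csiszár's sum identity give

$$\begin{aligned}
I(X^n;G^n)&=\sum_i\big[I(Y^{i-1};G_i|G_{i+1}^n)+I(X_i;G_i|Y^{i-1},G_{i+1}^n)\big]\\
&=n\big[I(U^k;Y|Q)+I(X;G|U^k,Q)\big].
\end{aligned}$$

Hence $\mathscr S$ contains the tuple with rate $R$ and $k$-th disturbance rate $(1/n)I(X^n;Z_1^n,\dots,Z_k^n)$.

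Only the marginal channels matter, so we may choose their coupling. Under the hypothesis of (c), make them physically degraded. The $k$-th disturbance rate is then $D_k$, which proves (c).

For (b), make them conditionally independent given $X$. The $k$-th disturbance rate is then at most $D_1+\dots+D_k$, and the same holds for every ordering of the receivers. By closure we may assume all $D_j>0$. Order the receivers by increasing $D_j^2E_j$, where the $E_j$ are i.i.d. exponential. Receiver $l$ precedes receiver $j$ with probability $D_j^2/(D_j^2+D_l^2)$. The average disturbance at receiver $j$ is therefore at most

$$D_j+\sum_{l\ne j}\frac{D_lD_j^2}{D_j^2+D_l^2}\le\frac{K+1}2D_j .$$

Time sharing with a constant input proves (b). ∎

## IV. Proofs for two disturbance constraints

### A. Proof of Theorem 2(a)

If $U$ determines $Z_1$, then the triple $(H(Y),I(Y;U),I(Y;U,Z_2))$ satisfies (1), by substitution. The symmetric statement holds if $U$ determines $Z_2$. By convexity, both statements hold conditionally on any further variable.

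Let $(R,D_1,D_2)$ be the point (2), and take $Q=(T,Y^{T-1})$ as above, so that $R=H(Y|Q)$. Put

$$b=I(Y;Z_2^n|Q)=\tfrac1nI(Y^n;Z_2^n),\qquad c=I(Y;Z_1^n,Z_2^n|Q)=\tfrac1nI(Y^n;Z_1^n,Z_2^n).$$

Then $b\le D_2$ and $c\le\min\{R,D_1+D_2\}$. Likewise $I(Y;Z_1^n|Q)\le D_1$.

Conditioning on $Q$ and taking $U=Z_1^n$ gives $(R,D_1,c)\in\mathscr I$. If $c\le D_2$, there is no loss, so assume $c>D_2$.

Take $U$ constant and condition on $(Q,Z_2^n)$, or on $(Q,Z_1^n,Z_2^n)$. This gives the points $(R-b,c-b,0)$ and $(R-c,0,0)$ of $\mathscr I$. The segment between them contains $(R-D_2,c-D_2,0)$, and $c-D_2\le D_1$.

Now mix $(R,D_1,c)$, with weight $D_2/c$, and $(R-D_2,D_1,0)$. The disturbance rates are $(D_1,D_2)$ and the loss in rate is

$$\frac{D_2(c-D_2)}c\le\min\Big\{\frac c4,\ \frac{D_1D_2}{D_1+D_2}\Big\}.\qquad∎$$

### B. Proof of Theorem 2(b)

*The channel.* Fix an integer $r\ge2$ and let $L$ be large. Put $N=kr^2$, $M=NL$, $\Lambda=2krL$, and $d=4r$. Terms $O(1)$ depend only on $k$ and $r$.

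Choose a bipartite graph on two copies of $\{0,1\}^M$, with independent edges of probability $2^{-\Lambda}$. Consider vertex sets $\mathcal A,\mathcal B$ on opposite sides, with $|\mathcal B|=b$ and $|\mathcal A|\le\min\{b,2^{\Lambda/2}\}$. They span at least $db$ edges with probability at most $(e|\mathcal A|2^{-\Lambda}/d)^{db}\le2^{-4Mb}$. There are at most $2\cdot2^{2Mb}$ such pairs of sets. Hence there is a graph with at least $2^{2M-\Lambda-1}$ edges in which

$$e(\mathcal A,\mathcal B)\le d\max\{|\mathcal A|,|\mathcal B|\}\quad\text{whenever}\quad\min\{|\mathcal A|,|\mathcal B|\}\le2^{\Lambda/2}.\tag{3}$$

View each vertex as $N$ blocks of $L$ bits. An input is a triple $(t,u,v)$, where $t\in[1:N]$ and $(u,v)$ is an edge. The outputs are $Z_1=u$, $Z_2=v$, and $Y=(A,B)=(u_t,v_t)$.

*Achievability.* Pick one edge uniformly and send it $N$ times, with $t=1,\dots,N$. By (2),

$$C(L,L)\ge(2M-\Lambda-1)/N\ge(2-2/r)L-1.$$

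*Evaluation of the inner bound.* We claim that every $p(x^k)$ satisfies

$$H(Y^k)-I\le(1+1/r)kL+O(1),\qquad\text{where } I=I(Z_1^k;Z_2^k).\tag{4}$$

This is trivial if $I\ge kL$, so assume $I<kL$. At coordinate $i$, call a vertex *heavy* if its marginal probability exceeds $2^{-\Lambda/2}$. Let $\mathcal E$ be the event that at some coordinate the outputs form an edge with no heavy end.

Consider the product of the marginals of $Z_1^k$ and $Z_2^k$. The probability of such an edge at coordinate $i$ is bilinear in two sub-probability vectors bounded by $2^{-\Lambda/2}$. It is thus maximized by uniform distributions on $2^{\Lambda/2}$ vertices, and is at most $d2^{-\Lambda/2}$ by (3). Data processing now gives

$$\mathrm P(\mathcal E)\le\frac{I+1}{\Lambda/2-\log(kd)}\le\frac1r+O(1/L).$$

By (3) and Hall's theorem, the edges with a heavy end on a given side can be oriented with all out-degrees at most $d$. So at each coordinate, all edges with a heavy end can be oriented with out-degrees at most $2d$.

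Outside $\mathcal E$, let $J$ be the set of coordinates whose edge points from $Z_{2i}$ to $Z_{1i}$, and put $G=(J,A_J,B_{J^c})$. On $\mathcal E$, let $G$ be a special symbol. Either side output determines $G$ once $J$, the $k$ block indices, and $k$ choices of an out-neighbor are given. Therefore

$$H(G)\le I+H(G|Z_1^k)+H(G|Z_2^k)\le I+O(1).$$

Since $H(Y^k|G)\le kL(1+\mathrm P(\mathcal E))$, this proves (4).

Apply (4) for each value of $U$, and note that $H(Y^k|Z_1^k,Z_2^k)\le k\log N$. The last inequality of (1) gives $2C_k(L,L)-2L\le(1+1/r)L+O(1)$. Letting $L\to\infty$ and then $r\to\infty$ completes the proof. ∎

### C. Proof of Theorem 3

We reduce from the halting problem, using three lemmas.

A *triangle system* consists of finite sets of generators $\Sigma$, labels $\mathcal L$, and tests $\mathcal T$, together with a relation $\mathcal P_s\subseteq\mathcal L^2$ for each $s\in\Sigma$. Each test $\tau$ specifies generators $a_\tau,b_\tau$ and a map $c_\tau:\mathcal L\to\Sigma$. We require *balance*: for every label $\lambda$ and generator $s$, each of the equations $a_\tau=s$, $b_\tau=s$, $c_\tau(\lambda)=s$ holds for at most $2|\mathcal T|/|\Sigma|$ tests.

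An *assignment* is a nonempty finite set $\Omega$ with labels $\lambda_\omega$ and permutations $\sigma_s$. Its *defect* is the fraction of pairs $(\omega,s)$ with $(\lambda_\omega,\lambda_{\sigma_s\omega})\notin\mathcal P_s$, plus the fraction of pairs $(\omega,\tau)$ with

$$\sigma_{a_\tau}\sigma_{b_\tau}\omega\ne\sigma_{c_\tau(\lambda_\omega)}\omega .\tag{5}$$

**Lemma 1.** There are an absolute constant $\varepsilon_0>0$ and an algorithm that maps each Turing machine to a triangle system, as follows. If the machine halts, some assignment has defect 0. Otherwise every assignment has defect at least $\varepsilon_0$.

From now on, $1/\delta$ is a large integer, $L$ is a multiple of $\delta^{-2}$, and

$$\Lambda=\delta^2L,\qquad M=(2+\delta)L,\qquad p=2^{-\Lambda}.$$

A *word* is an element of $\{0,1\}^M$. It consists of two $L$-bit *blocks* and a $\delta L$-bit *payload*. A random word is *light* when the value it takes has probability at most $2^{-5\Lambda}$, and *heavy* otherwise.

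**Lemma 2.** There is $L_0(\delta)\ge2\delta^{-3}$ such that for $L\ge L_0(\delta)$ one can compute a set $\mathcal G$ of pairs of words with the following properties.

(a) For any two fixed payloads, at least a fraction $p/2$ of the pairs of words with these payloads lie in $\mathcal G$.

(b) Let $(U,V),(U',V')\in\mathcal G$ have any joint distribution, and let $\mathcal E$ be the event that all four words are light. Then

$$I(U,U';V,V')\ge\Lambda\big(\mathrm P(\mathcal E)+\mathrm P(\mathcal E,\ U\ne U')\big)-6 .$$

Thus a fresh edge of $\mathcal G$ costs about $\Lambda$ bits of mutual information. The next lemma shows that the only way to pay half as much is to use each edge twice.

Consider $n$ *ports*, each assigned a *side* 1 or 2. Port $i$ carries a random pair $(U_i,V_i)\in\mathcal G$. Let $A_i$ and $B_i$ be the blocks of $U_i$ and $V_i$ whose number is the side of $i$.

**Lemma 3 (Pairing lemma).** For every $\varepsilon>0$, the following holds for all sufficiently small $\delta$, all $L\ge L_0(\delta)$, and all $n\ge1/\delta$. Suppose that

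$$H(A^n),\,H(B^n)\ge n(L-\Lambda),\qquad I(U^n;V^n)\le(\tfrac12+\delta)n\Lambda .$$

Then there are a random variable $\bar W$ with $I(\bar W;U^n)\le2n\Lambda$ and a partial matching of the ports, determined by $\bar W$, such that:

- matched ports $i,j$ have opposite sides and satisfy $U_i=U_j$;
- the expected number of unmatched ports is at most $\varepsilon n$.

*The channel.* Fix $\varepsilon$ small compared with $\varepsilon_0$, and fix $\delta\le\varepsilon$ as in Lemma 3. Both are absolute constants. Given a triangle system, put $\ell=\lfloor\delta L|\Sigma|/(12|\mathcal T|)\rfloor$. Choose $L\ge L_0(\delta)$ so large that $\ell\ge1$ and a generator and two labels fit in $\Lambda$ bits.

An input letter has $d=2|\Sigma|$ ports: for each $s\in\Sigma$, an *out-port* on side 1 and an *in-port* on side 2. Each port carries a pair $(u,v)\in\mathcal G$, and the payload of $v$ is zero. At a port of generator $s$, the payload of $u$ lists the name $s$, a pair in $\mathcal P_s$ (the *source* and *target* labels), and the following $\ell$-bit fields:

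- an $a$-field for each $\tau$ with $a_\tau=s$;
- a $b$-field for each $\tau$ with $b_\tau=s$;
- a $c$-field for each $\tau$ with $c_\tau(\text{source label})=s$.

By balance this fits in $\delta L$ bits, and the remaining bits are zero. A letter is allowed if there are a label $\lambda$ and *tags* $t_\tau\in\{0,1\}^\ell$ such that:

1. The source label at every out-port, and the target label at every in-port, equal $\lambda$.
2. At the in-ports, every $a$-field and $c$-field of a test $\tau$ equals $t_\tau$.
3. The $b$-field of $\tau$ at in-port $b_\tau$ equals the $a$-field of $\tau$ at out-port $a_\tau$.
4. The $b$-field of $\tau$ at out-port $b_\tau$ equals the $c$-field of $\tau$ at out-port $c_\tau(\lambda)$.

The output $Z_1$ lists the words $u$, and $Z_2$ lists the words $v$. The output $Y$ lists the tags and the blocks $A,B$ of all ports. The label and the tags are functions of $Z_1$, so $Y$ is a function of $(Z_1,Z_2)$. Put

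$$D_1=dL+|\mathcal T|\ell,\qquad D_2=dL,\qquad\text{so that}\quad\log|\mathcal Y|=D_1+D_2\le3dL .$$

*Achievability when the machine halts.* Take an assignment of defect 0, and index $N=|\Omega|$ channel uses by $\Omega$. There are $n=Nd$ ports. Pair out-port $s$ of $\omega$ with in-port $s$ of $\sigma_s\omega$.

Given a value of $Y^N$, both ports of such a pair carry the same $(u,v)$. Its blocks are those prescribed by $Y^N$ at the two ports, and its labels are $(\lambda_\omega,\lambda_{\sigma_s\omega})$. Its $a$- and $c$-fields are $t_\tau(\sigma_s\omega)$, and its $b$-fields are $t_\tau(\sigma_{a_\tau}\sigma_s\omega)$. Rules 1–4 hold because the defect is 0.

By Lemma 2(a), at least a fraction $(p/2)^{n/2}$ of the values of $Y^N$ put all $n/2$ pairs in $\mathcal G$. Choose one of these values uniformly. Then $Z_1^N$ is a function of the $A$ blocks and the tags, and $Z_2^N$ is a function of the $B$ blocks. By (2),

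$$C(D)\ge D_1+D_2-d(\Lambda+1)/2.\tag{6}$$

In particular, if no letter is allowed, the reduction may declare at once that the machine does not halt.

*Converse when the machine does not halt.* We show that

$$C(D)\le D_1+D_2-(1+\delta)d\Lambda/2.\tag{7}$$

Suppose not. Then for some large $N$ and some $p(x^N)$, with $n=Nd$,

$$H(Y^N)\ge N(D_1+D_2)-(1+\delta)n\Lambda/2,\qquad H(Z_1^N)+H(Z_2^N)\le N(D_1+D_2)+\delta n\Lambda/2 .$$

Since $H(Y^N)\le H(Z_1^N,Z_2^N)$, we get $I(Z_1^N;Z_2^N)\le(\frac12+\delta)n\Lambda$. The entropies of $A^n$, of $B^n$, and of the tags are each within $n\Lambda$ of their maximum. So Lemma 3 applies.

Let $\Xi$ consist of $\bar W$ and the $N$ labels. Given $\Xi$, the entropy of the tags is within $4n\Lambda$ of its maximum. Matched ports have equal payloads. Hence each matched pair joins an out-port and an in-port of the same generator $s$, and the labels of the two letters form a pair in $\mathcal P_s$. For each value of $\Xi$, extend the matching to permutations $\sigma_s$ of $\Omega=[1:N]$.

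On average, at most a fraction $2\varepsilon$ of the out-ports are unmatched. By balance, at most a fraction $12\varepsilon$ of the pairs $(\omega,\tau)$ use one of them in (5). For every other pair, rules 2–4 force

$$t_\tau(\sigma_{a_\tau}\sigma_{b_\tau}\omega)=t_\tau(\sigma_{c_\tau(\lambda_\omega)}\omega).$$

If (5) holds, this equates two distinct tags. For fixed $\tau$, the tags on the left are distinct for distinct $\omega$. A connected component of these equations that involves $v\ge2$ tags thus has at most $v$ equations, and it removes $(v-1)\ell\ge v\ell/2$ bits of entropy. The expected number of such equations is therefore at most $8n\Lambda/\ell=O(\delta)N|\mathcal T|$.

The expected defect is $O(\varepsilon+\delta)<\varepsilon_0$. This contradicts Lemma 1 and proves (7).

*Conclusion of the proof.* Since $\Lambda\ge2/\delta$, the bounds (6) and (7) differ by at least $\delta d\Lambda/4$. Their ratio is thus at most $1-\delta^3/12$. An approximation within the factor $\theta=1-\delta^3/13$ would decide the halting problem. ∎

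## Appendix

### A. Proof of Lemma 1

Let $\operatorname{tr}$ be the normalized trace and $\|A\|^2=\operatorname{tr}A^*A$.

A *tailored game* has a finite set of questions, a rational pmf $\mu$ on pairs $q=(x,y)$ of questions, and answers in $\mathbb F_2^k$. (Shorter answers are padded with unused coordinates.) Some coordinates of the answer to each question are *readable*. A pair of answers $(\xi,\zeta)$ with readable part $r$ is accepted if it satisfies a system of affine equations that depends on $(q,r)$. A *strategy* is a family of projective measurements $\{P^x_\xi\}$ on a finite-dimensional space. Its *value* is $\mathrm E_q\sum_{\text{accepted}}\operatorname{tr}(P^x_\xi P^y_\zeta)$. Write $\rho_x(\alpha)=\sum_\xi(-1)^{\alpha\cdot\xi}P^x_\xi$.

We use two known results.

- **[10, Theorem 1.1].** An algorithm maps each Turing machine to a tailored game with the following properties. If the machine does not halt, every strategy has value at most $1/2$. If it halts, there is a strategy of value 1 in which every $\rho_x(\alpha)$ is a signed permutation matrix, $\rho_x(\alpha)$ is diagonal when $\alpha$ is supported on readable coordinates, and $\rho_x(\alpha)$ commutes with $\rho_y(\beta)$ when $\mu(x,y)>0$.
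- **[13].** If matrices $M_\xi\succeq0$ sum to the identity and $\sum_\xi\|M_\xi\|^2>1-\eta$, then some projective measurement on the same space satisfies $\sum_\xi\|M_\xi-P_\xi\|^2\le9\eta$.

The conversion of such games into permutation tests in [14] has a gap that decreases with $k$. We avoid this loss by linearity testing and self-correction, in the manner of [15].

*Construction.* Write the equation $\alpha\cdot\xi+\beta\cdot\zeta=j$ as $(\alpha,\beta,j)$. Let $N_q(r)$ be the linear span of the equations for $(q,r)$ and of the equations that fix the readable part to $r$. A *selector* $\phi$ for $q$ picks one element $(\alpha_\phi(r),\beta_\phi(r),j_\phi(r))$ of $N_q(r)$ for every $r$. Let $\nu$ be the average of the two marginals of $\mu$.

Define *symbols* of two types, each type with total weight $1/2$. Symbols $(x,\alpha)$ are weighted by $\nu$ and a uniform $\alpha$. Symbols $(q,\phi)$ are weighted by $\mu$ and a uniform $\phi$. The set $\Sigma$ contains copies of the symbols, in numbers proportional to their weights.

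A label lists a readable answer for every question and a sign for every generator. An assignment thus defines signed permutation matrices $T_s$ by $T_se_\omega=\pm e_{\sigma_s\omega}$, with the sign read from $\lambda_\omega$. Let $r$ be the pair of readable answers to $q$ in $\lambda_\omega$. A random test is one of the following three equations, each with probability $1/3$:

$$\begin{aligned}
T_{x,\alpha}T_{x,\alpha'}e_\omega&=T_{x,\alpha+\alpha'}e_\omega,\\
T_{x,\alpha}T_{q,\phi}e_\omega&=T_{x,\alpha+\alpha_\phi(r)}e_\omega,\\
T_{y,\beta}T_{q,\phi}e_\omega&=(-1)^{j_\phi(r)}T_{y,\beta+\beta_\phi(r)}e_\omega .
\end{aligned}\tag{8}$$

In the first equation $x\sim\nu$, and in the others $q=(x,y)\sim\mu$. The variables $\alpha,\alpha',\beta,\phi$ are uniform. Each occurrence of a symbol is replaced by an independent uniform copy, separately for each $r$ on the right-hand side.

Let $\mathcal T$ be a list that realizes this distribution. For a fixed label, each of the three generators in a test has at most twice the uniform distribution, which gives balance. The permutation part of (8) is the negation of (5). The sign part involves only the labels of $\omega$ and $\sigma_{b_\tau}\omega$, and we define $\mathcal P_s$ by imposing it for all $\tau$ with $b_\tau=s$.

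*The machine halts.* Take the strategy of value 1, and label each basis vector $e_\omega$ by its readable answers. The two measurements for $q$ commute, and $P^x_\xi P^y_\zeta=0$ for rejected answers. Hence $\rho_x(\alpha)\rho_y(\beta)e_\omega=(-1)^je_\omega$ for all $(\alpha,\beta,j)\in N_q(r)$.

For all copies, put $T_{x,\alpha}=\rho_x(\alpha)$ and $T_{q,\phi}e_\omega=\rho_x(\alpha_\phi(r))e_\omega$. The latter is a signed permutation because $\rho_x$ preserves $r$. Record the signs in the labels. Then (8) always holds, so the defect is 0.

*The machine does not halt.* Let $o(1)$ denote quantities that tend to 0 with the defect, uniformly in the game. By balance, (8) holds with probability $1-o(1)$ for uniform $(\omega,\tau)$.

Let $f_x(\alpha)$ be the average of $T_s$ over the copies of $(x,\alpha)$. Put $F_\xi=\mathrm E_\alpha(-1)^{\alpha\cdot\xi}f_x(\alpha)$ and $M_\xi=F_\xi^*F_\xi$. By Parseval's identity, $\sum_\xi M_\xi\preceq\mathrm{Id}$. On average over $x\sim\nu$, the first test gives

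$$\sum_\xi\operatorname{tr}(M_\xi F_\xi)=\mathrm E\operatorname{tr}\big(f_x(\alpha+\alpha')^*f_x(\alpha)f_x(\alpha')\big)=1-o(1).$$

Both $\sum\|M_\xi\|^2$ and $\sum\|F_\xi\|^2$ are at most 1. So both equal $1-o(1)$, and $\sum\|M_\xi-F_\xi\|^2=o(1)$.

Add $\mathrm{Id}-\sum M_\xi$, whose trace is $o(1)$, to one of the $M_\xi$, and apply [13]. This yields a strategy $\{P_\xi^x\}$ with $\mathrm E\|f_x(\alpha)-\rho_x(\alpha)\|^2=o(1)$. Since $T_s$ and $\rho_x(\alpha)$ are unitary, it follows that $\mathrm E\|T_s-\rho_x(\alpha)\|^2=o(1)$ for a random copy $s$ of $(x,\alpha)$.

In the second test, $T_{q,\phi}e_\omega$ is, up to sign, a uniform basis vector independent of $\alpha$. Also $\alpha+\alpha_\phi(r)$ is uniform and independent of $\omega$. We may therefore replace both matrices $T_{x,\cdot}$ by $\rho_x(\cdot)$, with mean square error $o(1)$. Treating the third test in the same way, we obtain, up to mean square error $o(1)$,

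$$\rho_x(\alpha_\phi(r))e_\omega\approx T_{q,\phi}e_\omega\approx(-1)^{j_\phi(r)}\rho_y(\beta_\phi(r))e_\omega .$$

Take the inner product of the two outer vectors and average over $\phi$ and $\omega$. Let $\Pi_r$ project onto the basis vectors whose label gives the readable pair $r$ for $q$. We get

$$\mathrm E_q\sum_{\text{accepted}}\operatorname{tr}\big(\Pi_{r(\xi,\zeta)}P^x_\xi P^y_\zeta\big)=1-o(1).$$

Each summand equals $\operatorname{tr}(P^y_\zeta\Pi_rP^x_\xi\cdot P^x_\xi P^y_\zeta)$. Moreover, $\sum_{r,\xi,\zeta}\|P^y_\zeta\Pi_rP^x_\xi\|^2=1$ and $\|P^x_\xi P^y_\zeta\|^2=\operatorname{tr}(P^x_\xi P^y_\zeta)$. By the Cauchy–Schwarz inequality, the strategy has value $1-o(1)$. Since its value is at most $1/2$, the defect is at least an absolute constant. ∎

### B. Proof of Lemma 2

The argument is a variant of the probabilistic construction of non-malleable two-source extractors [16]. Include each pair of words in $\mathcal G$ independently with probability $p$. By the Chernoff bound, (a) holds with high probability.

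Let $m=2^{3\Lambda}$. Consider two lists $(u_a,u'_a)_a$ and $(v_b,v'_b)_b$ of length at most $m$, such that none of the four sequences of words has a repeated entry. We require that:

- at most $6pm^2$ index pairs $(a,b)$ have $(u_a,v_b)\in\mathcal G$;
- at most $18p^2m^2$ index pairs have $(u_a,v_b),(u'_a,v'_b)\in\mathcal G$ and $u_a\ne u'_a$.

The first count is a sum of independent indicators. In the second, each indicator shares an edge variable with at most two others, so the indicators split into three classes of independent ones. By the Chernoff bound, given lists violate a requirement with probability at most $4\cdot2^{-6p^2m^2}$. There are at most $2^{5Mm}$ pairs of lists, and $p^2m=2^\Lambda\ge M$ for large $L$. So a suitable $\mathcal G$ exists, and it can be found by exhaustive search.

To prove (b), let $\mathrm P_0$ be the product of the laws of $(U,U')$ and $(V,V')$. Let $\mathcal E_1$ be the event that all four words are light and both pairs lie in $\mathcal G$. Let $\mathcal E_2=\mathcal E_1\cap\{U\ne U'\}$.

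Draw $m$ independent samples from each of the two laws. Discard every sample that has a heavy entry or repeats an entry of an earlier sample in the same position. A sample with light entries is discarded with probability at most $2m2^{-5\Lambda}=2p^2$. Averaging the two requirements over the remaining lists gives

$$\mathrm P_0(\mathcal E_1)\le6p+4p^2\le10p,\qquad\mathrm P_0(\mathcal E_2)\le22p^2 .$$

Thus $f=\Lambda(\mathbf 1_{\mathcal E_1}+\mathbf 1_{\mathcal E_2})$ satisfies $\mathrm E_02^f\le33$. The variational inequality $I(U,U';V,V')\ge\mathrm Ef-\log\mathrm E_02^f$ proves (b). ∎

### C. Proof of the pairing lemma (Lemma 3)

Write $U=U^n$, $V=V^n$, $\bar H=H/L$, and $\bar I=I/\Lambda$. The notation $a\lesssim b$ means $a\le b+O(\delta n)$ with an absolute constant, and $a\approx b$ means that this holds in both directions. Terms $o(1)$ tend to 0 with $\delta$, uniformly in all other quantities. Since $\Lambda\ge1/\delta$, conditioning on a random subset of $[1:n]$ changes $\bar H$ and $\bar I$ by $O(\delta n)$.

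Let $W$ be a copy of $U$ drawn conditionally independently given $V$. Then $I(V;U,W)\le2n\Lambda$. Hence every random set $J$ satisfies

$$\bar H(A_J|V,W,J)\approx\mathrm E|J|\approx\bar H(B_J|U,W,J).\tag{9}$$

*A basic inequality.* The heavy values of a random word form a list of size at most $2^{5\Lambda}$. For any list of this size, and any block $G_0$ of a random word $G$, splitting the entropy according to membership in the list gives

$$\mathrm P(G\in\text{list})\le1-\bar H(G_0)+O(\delta),\qquad\mathrm P(G\text{ light})\ge\bar H(G)/2-O(\delta).\tag{10}$$

Let $\Xi$ be a random variable that determines a set $J$. Let $g(J|\Xi)$ be the largest expected number of $i\in J$ for which $V_i$ lies in a list of size $2^{5\Lambda}$ depending on $(i,U,\Xi)$. We claim that

$$\bar I(U_J;V_J|\Xi)\gtrsim\tfrac12\bar H(U_J|\Xi)-g(J|\Xi),\qquad g(J|\Xi)\lesssim\mathrm E|J|-\bar H(B_J|U,\Xi).\tag{11}$$

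The second bound follows from (10) and subadditivity of entropy. For the first, use

$$I(U_J;V_J|\Xi)\ge\sum_{i\in J}I(U_i;V_i\,|\,\Xi,U_{J\cap[1:i-1]}),$$

with the sum taken for each value of $\Xi$. By Lemma 2(b) with $(U',V')=(U,V)$, each term is at least $\Lambda(\mathrm P(U_i\text{ light})-\mathrm P(V_i\text{ heavy}))-6$, where lightness refers to the conditional laws. Now apply (10) and sum.

*Step 1: the ports determined by a given set.* Fix $S\subseteq[1:n]$ and put $x=\bar H(V_S|U)$. Among the sets $F\supseteq S$ that are functions of $(U,V)$, choose one that minimizes $H(F,V_F|U)-10\Lambda\,\mathrm E|F|$. Comparison with $F=S$ gives

$$\bar H(F,V_F|U)\lesssim x.\tag{12}$$

Let $F_1\subseteq F^c$ be the set of ports counted by $g(F^c|F,V_F)$. Adding $F_1$ to $F$ raises the entropy term by at most $n+5\Lambda\mathrm E|F_1|$. By minimality, $\mathrm E|F_1|\le n/(5\Lambda)\lesssim0$. Hence (11) and (9) give $\bar I(U;V|F,V_F)\gtrsim(n-\mathrm E|F|)/2$. Since $\bar I(U;V|F)\lesssim n/2$, the chain rule gives

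$$\bar I(U;V_F|F)\lesssim\mathrm E|F|/2.\tag{13}$$

Apply (11) with $J=\Xi=F$. Here $g\lesssim0$ by (9), so $\bar H(U_F|F)\lesssim\mathrm E|F|$. Together with (9) and (12), this yields

$$\bar H(U_S)\lesssim\bar H(U_F|F)\lesssim\mathrm E|F|\lesssim x\le\bar H(V_S).$$

The hypotheses are symmetric in $U$ and $V$, so also $\bar H(V_S)\lesssim\bar H(U_S)$. All five quantities therefore agree up to $O(\delta n)$. In particular, $\bar H(U_F|U_S,F)\lesssim0$, and by (13),

$$\bar I(U_S;V_S)\lesssim x/2.\tag{14}$$

We next remove the dependence of $F$ on $V$. Let $F'$ be a copy of $F$ that is conditionally independent of $V$ given $U$. By (9),

$$\mathrm E|F\cup F'|\lesssim\bar H(U_{F\cup F'}|F,F')\le\bar H(U_F|F)+\bar H(U_{F'}|U_S,F')\lesssim\mathrm E|F| .$$

Thus $\mathrm E|F'\setminus F|\lesssim0$, and (12) gives

$$\bar H(V_{F'}|U,F')\lesssim x\approx\mathrm E|F'| .\tag{15}$$

*Step 2: a closure operator.* Put $\gamma=\delta^{1/4}$ and $m=\lfloor\gamma n\rfloor$, so that $\delta n/\gamma=o(m)$. For each value $u$ of $U$, define

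$$h(T)=\bar H(V_T|U=u),\qquad\psi(S)=\min_{T\supseteq S}\,[\,h(T)-\gamma|T|\,].$$

By submodularity, there is a largest minimizer $\mathrm{cl}(S)$, and it is increasing in $S$.

Put $y=\mathrm E\,h(\mathrm{cl}(S))$ and $z=\mathrm E|\mathrm{cl}(S)|$. Clearly $y\ge x$. By (9), $y\ge\bar H(B_{\mathrm{cl}(S)}|U)\approx z$. Taking $T=F'$ and using (15) gives $y-\gamma z\lesssim(1-\gamma)x$. These three bounds imply $z\lesssim y\lesssim x$ and $z\ge x-O(\delta n/\gamma)$. Hence, for every $S$,

$$y=x+o(m),\qquad z=x+o(m),\qquad\bar H(V_S|B_{\mathrm{cl}(S)},U)=o(m).\tag{16}$$

Now list the ports in uniformly random order $i_1,i_2,\dots$, and put

$$S_r=\{i_1,\dots,i_r\},\qquad T_r=\mathrm{cl}(S_r),\qquad\Delta_r=T_r\setminus T_{r-1}.$$

For $r\le m$, conditioning on $V_{S_{r-1}}$ removes at most $3mL$ bits from $H(A^n)$ and from $H(B^n)$. Since $i_r$ is uniform on the remaining ports, (10) shows that $U_{i_r}$ and $V_{i_r}$ are conditionally light with probability $1-o(1)$. Lemma 2(b) and the chain rule give $\mathrm E\,\bar I(U_{S_m};V_{S_m})\ge m-o(m)$.

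By (14), the mean of $x$ for $S=S_m$ is at least $2m-o(m)$, and it is trivially at most $(2+\delta)m$. So (16) gives

$$\mathrm E|T_m|=2m+o(m),\qquad\mathrm E\,\psi(S_m)=2m+o(m).\tag{17}$$

Let $r$ be uniform on $[1:m]$. Say that a statement holds *typically* if it holds with probability $1-o(1)$ over $u$, the order, and $r$. Define

$$t_r=\bar H(V_{i_r}|V_{T_{r-1}},U=u),\qquad s_r=\bar H(V_{i_r}|V_{T_{r-1}},B_{\Delta_r},U=u).$$

Taking $T=T_{r-1}\cup\{i_r\}$ shows that $\psi(S_r)-\psi(S_{r-1})\le t_r\le2+\delta$. Since $\psi(\emptyset)\le0$, (17) implies that typically $t_r\ge2-o(1)$.

Next, given the set $S_r$, the port $i_r$ is uniform on it and $T_r$ is fixed. Also $(V_{T_{r-1}},B_{\Delta_r})$ determines $(V_{S_{r-1}},B_{T_r})$. Conditionally on $U=u$,

$$\sum_{i\in S_r}H(V_i|V_{S_r\setminus\{i\}},B_{T_r})\le H(V_{S_r}|B_{T_r}).$$

By (16), $\mathrm Es_r\le o(m)/r$ for each fixed $r$. So typically $s_r=o(1)$, and then

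$$|\Delta_r|\ge\bar H(B_{\Delta_r}|V_{T_{r-1}},U=u)\ge t_r-s_r\ge2-o(1).\tag{18}$$

On the other hand, (17) bounds the mean of $|\Delta_r|$ by $2+o(1)$. Thus typically $|\Delta_r|=2$. Moreover, $i_r\in\Delta_r$ whenever $t_r>0$. So typically $\Delta_r=\{i_r,j_r\}$ for some $j_r\ne i_r$.

*Step 3: the two ports carry the same word.* The pair $(W,V)$ has the same law as $(U,V)$, so we may form the sets of Step 2 from $W$ in place of $U$. Since $U\to V\to W$ is a Markov chain, for every order we have

$$\bar I(U;V)\ge\bar I(U;V|W)\ge\sum_{r=1}^m\bar I(U_{\Delta_r};V_{\Delta_r}|W,V_{T_{r-1}})+\bar I(U;V|W,V_{T_m}).\tag{19}$$

Apply (11) to the last term, with $J=T_m^c$ and $\Xi=(W,V_{T_m})$. By (9), $\bar H(U_J|\Xi)\gtrsim n-z$ and $\bar H(B_J|U,\Xi)\gtrsim n-y$, where $y,z$ refer to $S=S_m$. Hence $g\lesssim y-z=o(m)$.

By (17), the last term of (19) has mean at least $n/2-m-o(m)$. The sum in (19) therefore has mean at most $m+o(m)$.

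Consider a typical term of this sum, for a given value $w$ of $W$. By (18) and (10), $V_{i_r}$ and $V_{j_r}$ are conditionally light with probability $1-o(1)$. The same is typically true of $U_{i_r}$ and $U_{j_r}$, because the sets $\Delta_r$ are disjoint and so

$$\mathrm E\sum_{r=1}^m\big(|\Delta_r|-\bar H(A_{\Delta_r}|V,W=w)\big)\le n-\bar H(A^n|V,W)=o(m).$$

By Lemma 2(b), a typical term is at least $1+\mathrm P(U_{i_r}\ne U_{j_r}|W=w)-o(1)$. The other terms are nonnegative. It follows that, with probability $1-o(1)$, both $\Delta_r=\{i_r,j_r\}$ and $U_{i_r}=U_{j_r}$ hold.

*Step 4: the matching.* Fix $r$ and $S=S_{r-1}$ for which this probability is still $1-o(1)$. Define $\pi(i)=j$ if $\mathrm{cl}(S\cup\{i\})\setminus\mathrm{cl}(S)=\{i,j\}$ with $j\ne i$, and $\pi(i)=i$ otherwise. The map $\pi$ is determined by $W$. Since $i_r$ is uniform outside $S$, the set

$$\mathcal N=\{i:\pi(i)\ne i,\ U_{\pi(i)}=U_i\}$$

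has expected size $n-o(n)$. Put $\bar W=(W,\mathcal N)$. Then $I(\bar W;U)\le I(V;U)+n\le2n\Lambda$.

Consider the graph on the ports with edges $\{i,\pi(i)\}$ for $i\in\mathcal N$. The word $U_i$ is constant on each component. A component therefore contributes at most $L$ bits to $H(A^n|\bar W)$ for each side that it meets. Since $\bar H(A^n|\bar W)\approx n$, the sum over components of (size minus number of sides) has mean $O(\delta n)$.

A component for which this difference is positive has size at most three times the difference. Singleton components lie outside $\mathcal N$. Hence, on average, all but $o(n)$ ports lie in components that consist of two ports on opposite sides. These components form the required matching. ∎
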